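\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Log}{Log}

\title{Components of the space of foliations from cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe irreducible components of the space of codimension one foliations on $\PP^n$, $n\ge 3$, whose very general element is neither defined by a closed rational $1$-form nor pulled back from a surface. These foliations become logarithmic on a cyclic cover, which can have any order. The new components exist in every degree $d\ge4$ and are asymptotically at least as numerous as the logarithmic ones. The proof rests on a stability theorem for algebraic integrating factors. As an application, we show that the structure theorem of Loray, Pereira and Touzet for degree three has no direct analogue in degree four.
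\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\Fol_d(\PP^n)\subset \PP H^0(\PP^n,\Omega^1_{\PP^n}(d+2))$ be the space of codimension one foliations of degree $d$ on $\PP^n$, $n\ge3$. Since the classification in degree two by Cerveau and Lins Neto \cite{CLN96}, many of its irreducible components have been found. They include the logarithmic components \cite{Calvo,CGM}, the pull-back components \cite{CLE}, and components attached to group actions \cite{CCGL,CuP}. In every component that has been described, as far as we know, the general element satisfies the following alternative.
\begin{itemize}
\item[$(*)$] The foliation is defined by a closed rational $1$-form, or it is the pull-back of a foliation on a surface under a rational map.
\end{itemize}
By deforming lines along leaves, Loray, Pereira and Touzet \cite{LPT} proved a precise form of $(*)$ for all foliations of degree three on $\PP^3$. Da Costa, Lizarbe and Pereira \cite{CLP} extended it to $\PP^n$ and used it to list the components of degree three whose general element has no rational first integral. Partial results in degree four are given in \cite{FM}.

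Individual foliations violating $(*)$ are known. Examples come from Hilbert modular groups \cite[Section 5.4]{CLLPT}, and quotients of linear foliations by the inversion are another source, see for instance \cite{BP}. The components containing such foliations have not been described. In this paper we determine an infinite series of them.

\subsection{Cyclic covers}
Fix coprime integers $0<j<m$ and a primitive $m$-th root of unity $\zeta$. Choose homogeneous coordinates $(x:y:z_2:\cdots:z_n)$ on $\PP^n$ and write $x=a^m$, $y=b^m$. We grade
\[
R=\C[a,b,z_2,\dots,z_n]\quad\text{by}\quad \deg a=\deg b=1,\quad \deg z_l=m .
\]
For $g\in R_e$ put $g^{(k)}=g(\zeta^ka,b,z)$. The norm $\prod_{k=0}^{m-1}g^{(k)}$ is a form of degree $e$ on $\PP^n$.

Let $(d_1,\dots,d_s)$ be a partition of $d+1$. Take $g_i\in R_{d_i}$ and $\lambda_i\in\C$. Let $P_i$ be the norm of $g_i$, let $P=P_1\cdots P_s$, and set
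\begin{equation}\label{E:def}
\eta=\sum_{i=1}^s\lambda_i\sum_{k=0}^{m-1}\zeta^{-jk}\,\frac{dg_i^{(k)}}{g_i^{(k)}},
\qquad \omega=a^{m-j}\,b^{j}\,P\,\eta .
\end{equation}
Then $\omega$ is an integrable section of $\Omega^1_{\PP^n}(d+2)$. Let $\Log_{m,j}(d_1,\dots,d_s)$ be the closure in $\Fol_d(\PP^n)$ of the set of foliations obtained by varying the coordinates, the $g_i$ and the $\lambda_i$.

We call the partition \emph{admissible} if $s\ge3$, every part is equal to $1$ or is at least $m$, and at least two parts are at least $m$. When $m=2$ we also require at least one odd part.

\begin{THM}\label{THM:A}
Let $n\ge3$ and let $(d_1,\dots,d_s)$ be an admissible partition of $d+1$.
\begin{enumerate}
\item $\Log_{m,j}(d_1,\dots,d_s)$ is an irreducible component of $\Fol_d(\PP^n)$.
\item Its very general element is virtually transversely Euclidean, with linear monodromy of order $m$. It is not defined by a closed rational $1$-form, and it is not a pull-back from a surface.
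\item The component determines $m$, the pair $\{j,m-j\}$ and the partition.
\end{enumerate}
\end{THM}

Let $p(k)$ be the number of partitions of $k$. The case $m=2$ alone gives $(1+o(1))\,p(d+1)$ components as $d\to\infty$. This is asymptotic to the number $p(d+2)-1$ of logarithmic components. The partition $(1,m,m)$ shows that every finite cyclic group is the linear monodromy group of the very general element of some component.

\subsection{Stability of integrating factors}
Let $\F$ be a foliation on a projective manifold $X$, defined by $\omega\in H^0(X,\Omega^1_X\otimes N)$ without divisorial zeros. A non-zero $G\in H^0(X,N^{\otimes m})$ is an \emph{integrating factor of order $m$} if
\begin{equation}\label{E:IF}
m\,G\,d\omega=dG\wedge\omega .
\end{equation}
This says that $\eta=\omega/G^{1/m}$ is a closed rational $1$-form on the cyclic cover $Y\to X$ defined by $G^{1/m}$. In particular $\F$ is virtually transversely Euclidean in the sense of \cite{LPT}.

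\begin{THM}\label{THM:B}
Let $G$ be an integrating factor of order $m$ such that $\eta$ is a linear combination of logarithmic differentials of rational functions on $Y$. Assume that:
\begin{enumerate}
\item $\F$ is not a pull-back from a surface;
\item every invariant algebraic hypersurface is contained in $\{G=0\}$;
\item every component of $\{G=0\}$ of multiplicity $m$ has infinite linear holonomy;
\item every component of multiplicity less than $m$ contains a codimension two component of the singular set of $\F$, at whose general point the reduced hypersurface $\{G=0\}$ is smooth.
\end{enumerate}
Then every integrable $\omega'\in H^0(X,\Omega^1_X\otimes N)$ sufficiently close to $\omega$ has an integrating factor of order $m$.
\end{THM}

The closest earlier results are the stability theorems for logarithmic foliations of Calvo-Andrade \cite{Calvo} and of Cukierman, Gargiulo Acea and Massri \cite{CGM}. They concern $m=1$ and poles in general position. They do not apply on the cover $Y$, since one does not know in advance that the branch divisor remains invariant under deformation. Theorem \ref{THM:B} requires no ampleness and no normal crossing assumption.

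\subsection{Degree four}
A foliation is \emph{purely transcendental} if no algebraic subvariety of positive dimension through a very general point is tangent to it.

\begin{THM}\label{THM:C}
Let $n\ge3$.
\begin{enumerate}
\item $\Fol_d(\PP^n)$ has a component whose very general element violates $(*)$ if and only if $d\ge4$.
\item $\Fol_d(\PP^n)$ has a component whose very general element is purely transcendental and not defined by a closed rational $1$-form if and only if $d\ge2n-2$.
\item The orbits under $\mathrm{PGL}_4(\C)$ of the foliations defined by
\begin{align*}
\omega={}&\lambda_1(z^2-xy)(w^2-xy)\,(y\,dx-x\,dy)\\
&+\lambda_2(y-x)(w^2-xy)\,\big(z\,d(xy)-2xy\,dz\big)\\
&+\lambda_3(y-x)(z^2-xy)\,\big(w\,d(xy)-2xy\,dw\big)
\end{align*}
form a dense subset of a component of $\Fol_4(\PP^3)$ of dimension $17$.
\end{enumerate}
\end{THM}

The ``only if'' parts follow from \cite{LPT,CLP}; the ``if'' parts and (3) are new. We do not classify all the components of degree four, and we do not determine the scheme structure along the new components. Their elements are transversely affine, so they are consistent with the conjecture recalled in \cite{CLN13} that every foliation on $\PP^n$ is transversely projective or a pull-back from a surface.

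\subsection{Structure of the paper}
Section \ref{S:leafwise} contains a preliminary result on $1$-forms that are closed along the leaves of a logarithmic foliation. Section \ref{S:stability} proves Theorem \ref{THM:B} in a more precise formal version. Theorem \ref{THM:A} is proved in Section \ref{S:cyclic} and Theorem \ref{THM:C} in Section \ref{S:four}.

\section{Forms closed along the leaves}\label{S:leafwise}

Let $Y$ be an irreducible projective variety with function field $K$, and let
\[
\eta=\sum_{i=1}^r\lambda_i\frac{dt_i}{t_i},\qquad t_i\in K^*,\quad \lambda_1,\dots,\lambda_r \text{ linearly independent over }\Q .
\]
Every linear combination of logarithmic differentials can be written in this way.

\begin{lemma}\label{L:tangent}
Let $Z$ be an irreducible subvariety at whose generic point the $t_i$ are units. Then $\eta_{|Z}=0$ if and only if all the $t_i$ are constant on $Z$.
\end{lemma}
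\begin{proof}
Suppose $\eta_{|Z}=0$. For every prime divisor $E$ on a smooth projective model of $Z$, the residue $\sum\lambda_i\,\mathrm{ord}_E(t_i)$ vanishes. Hence the $t_i$ have no zeros or poles on this model. The converse is clear.
\end{proof}

In the rest of this section we assume that $t_1,t_2,t_3$ are algebraically independent.

\begin{prop}\label{P:relative}
If $\beta$ is a rational $1$-form on $Y$ with $\eta\wedge d\beta=0$, then $\beta-\gamma\eta$ is closed for some $\gamma\in K$.
\end{prop}

Relative cohomology problems of this type go back to Berthier and Cerveau \cite{BC}. Cohomology jump loci were applied to foliations by Cousin and Pereira \cite{CP}. Item (1) of the next lemma is an elementary case of the generic vanishing theorem of Gabber and Loeser \cite{GL}.

\subsection{Twisted cohomology}
For $\tau\in\C$ put $\nabla_\tau=d-\tau\eta\wedge$. Let $U\subset Y$ be a smooth affine open set on which the $t_i$ are units. The connection $\nabla_\tau$ has regular singularities. By \cite{Del70}, the complex $(\Omega^\bullet(U),\nabla_\tau)$ computes the cohomology of the local system $\cL_\tau$ spanned by $\prod t_i^{\tau\lambda_i}$.

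\begin{lemma}\label{L:vanishing}
\begin{enumerate}
\item After shrinking $U$, we have $H^2(U,\cL_\tau)=0$ for all $\tau$ outside a countable set.
\item For every $U$ and every $\tau\ne0$, we have $H^1(U,\cL_\tau)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By generic topological triviality \cite[Corollaire 5.1]{Verdier}, we can shrink $U$ so that $(t_1,t_2,t_3)$ and the coordinate projections give a tower of locally trivial topological fibrations
\[
U\xrightarrow{\,f\,}V_3\xrightarrow{\,p_3\,}V_2\xrightarrow{\,p_2\,}V_1\xrightarrow{\,p_1\,}\{\mathrm{pt}\},
\]
where $V_l$ is Zariski open in $(\C^*)^l$.

Put $\rho_i=\exp(2\pi\sqrt{-1}\,\tau\lambda_i)$. As functions of $\tau$, the $\rho_i$ are algebraically independent. So their values are algebraically independent over $\Q$ for $\tau$ outside a countable set. Fix such a $\tau$ and let $k_l=\Q(\rho_i: i>l)$. Write $\cL_\tau=\mathcal M\otimes\cL^1\otimes\cL^2\otimes\cL^3$, where $\cL^l$ is spanned by $t_l^{\tau\lambda_l}$ and $\mathcal M$ is defined over $k_3$.

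Let $\mathcal N$ be a local system of finite rank on $V_l$ defined over $k_l$. Every fiber of $p_l$ contains a small loop around $t_l=0$. The monodromy of $\mathcal N\otimes\cL^l$ along this loop does not have the eigenvalue $1$, because $\rho_l$ is transcendental over $k_l$. Hence $p_{l*}(\mathcal N\otimes\cL^l)=0$. The higher direct images are local systems defined over $k_{l-1}$.

We apply this first to the local systems $R^qf_*\mathcal M$, and then go down the tower using the projection formula. At each of the three steps, the lowest degree in which the direct image can be non-zero increases by one. Thus $H^q(U,\cL_\tau)=0$ for $q\le2$.

(2) We use the following consequence of \cite{Arapura} and \cite[Theorem 1]{ACM}. If a rank one local system on a smooth quasi-projective variety has non-zero $H^1$, then it has finite order, or it has finite order on the general fiber of a non-constant morphism to a curve.

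Suppose $H^1(U,\cL_\tau)\ne0$. Let $Z$ be $U$ in the first case, and a component of a general fiber in the second. For every prime divisor $E$ on a smooth projective model of $Z$, we have $\tau\sum\lambda_i\,\mathrm{ord}_E(t_i)\in\Q$. The $\tau\lambda_i$ are independent over $\Q$, so the vectors $(\mathrm{ord}_E(t_i))_i$ all lie on one line. Therefore the $t_i$ generate a group of rank at most one in $\C(Z)^*/\C^*$. It follows that $\C(t_1,\dots,t_r)$ has transcendence degree at most two, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{P:relative}}
Consider the vector space
\[
\mathbf H=\{\beta\in\Omega^1_K:\eta\wedge d\beta=0\}\big/(dK+K\eta).
\]
If $\eta\wedge d\beta=0$, then $d\beta=\eta\wedge\beta_1$ for a rational $1$-form $\beta_1$. It is unique modulo $\eta$ and satisfies $\eta\wedge d\beta_1=0$. The rule $\partial[\beta]=[\beta_1]$ defines an endomorphism of $\mathbf H$. If $\beta_1=df+g\eta$, then $\beta+f\eta$ is closed. So we must prove that $\partial=0$.

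\smallskip
\emph{Every class is killed by a non-zero polynomial in $\partial$.} Choose $U$ as in Lemma \ref{L:vanishing}(1), with $\beta$ regular on $U$. The form $\eta\wedge\beta$ is $\nabla_\tau$-closed for all $\tau$, so it is $\nabla_\tau$-exact for uncountably many $\tau$. Since $\Omega^1(U)$ has countable dimension, one finite-dimensional subspace contains primitives for infinitely many $\tau$. The resulting linear system is then solvable over $\C(\tau)$. Clearing denominators gives
\[
q(\tau)\,\eta\wedge\beta=\nabla_\tau\Big(\sum_k\xi_k\tau^k\Big),\qquad 0\ne q=\sum_k q_k\tau^k ,
\]
with finite sums. Thus $d\xi_k=\eta\wedge(\xi_{k-1}+q_k\beta)$, that is, $\partial[\xi_k]=[\xi_{k-1}]+q_k[\beta]$. Applying $\partial^k$ and summing over $k$, we get $q(\partial)[\beta]=0$.

\smallskip
\emph{There are no non-zero eigenvalues.} Suppose $\partial[\beta]=\tau[\beta]$ with $\tau\neq0$. Then $d\beta=\eta\wedge(\tau\beta+df)$ for some $f\in K$, so $\nabla_\tau(\beta+f\eta)=0$. By Lemma \ref{L:vanishing}(2), $\beta+f\eta=dg-\tau g\eta$ for some $g\in K$. Hence $[\beta]=0$.

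\smallskip
\emph{If $\partial^2[\beta]=0$, then $\partial[\beta]=0$.} In this case we can choose $\beta_1$ closed. Let $U$ be a smooth affine open set on which $\beta$ and $\beta_1$ are regular and the $t_i$ are units. We use the mixed Hodge structure of $U$ \cite{Del71}. Write $[\beta_1]=[\ell]+[\bar\theta]$ in $H^1(U,\C)$, where $\ell$ is logarithmic and $\theta$ is holomorphic on a normal crossing compactification.

The conjugate of $[\eta]$ is the class of $\eta'=-\sum\bar\lambda_i\,dt_i/t_i$, so $[\eta]\in F^1\cap\overline{F^1}$. Since $\eta\wedge\beta_1$ is exact,
\[
[\eta]\cup[\bar\theta]=-[\eta]\cup[\ell]\in W_3\cap\overline{F^2}\cap F^2=0 .
\]
Logarithmic forms inject into cohomology. Hence $\eta\wedge\ell=0$ and $\eta'\wedge\theta=0$.

Write $\theta=g\eta'$. Both forms are closed, so $g$ is a first integral of $\eta'$. It is constant by Lemma \ref{L:tangent}. It is zero because $\eta'$ has a pole. Therefore $\beta_1=\ell+df$ with $\ell\in K\eta$, and $[\beta_1]=0$ in $\mathbf H$.

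\smallskip
The first two steps show that $\partial$ is locally nilpotent. The third then gives $\partial=0$. \qed

\section{Stability of integrating factors}\label{S:stability}

We keep the hypotheses of Theorem \ref{THM:B} and write $\eta=\sum\lambda_i\,dt_i/t_i$ as in Section \ref{S:leafwise}. The $t_i$ generate a field of transcendence degree at least three. Otherwise their fibers would project to a covering family of subvarieties of codimension at most two tangent to $\F$. Then $\F$ would be a pull-back from a surface by \cite[Lemma 2.4]{LPT18}. So Proposition \ref{P:relative} applies.

\subsection{Control of the poles}
By (\ref{E:IF}), every component $H$ of $\{G=0\}$ is invariant. Since $\eta$ is logarithmic, the multiplicity $\nu$ of $H$ is at most $m$. We attach to $H$ a regular local ring $A_H$.
\begin{itemize}
\item If $\nu=m$, it is the local ring of $X$ at the generic point of $H$.
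\item If $\nu<m$, it is the local ring of $X$ at the generic point of a subvariety $Z\subset H$ given by hypothesis (4).
\end{itemize}
We trivialize $N$ over $A_H$. Let $p_0\in A_H$ be an equation of $H$, so that $G$ is a unit times $p_0^\nu$.

\begin{lemma}\label{L:poles}
Let $\gamma\in A_H[1/p_0]$. If $d\gamma\wedge\omega$ has at most a simple pole along $H$, then so does $\gamma$.
\end{lemma}
\begin{proof}
We work analytically at a general point of $H$ if $\nu=m$, and of $Z$ if $\nu<m$. Choose a coordinate $p$ with $G=p^\nu$ and write $\omega=A\,dp+p\rho$. The function $A$ is not identically zero on $H$. Equation (\ref{E:IF}) gives
\begin{equation}\label{E:A}
dA=(1-\nu/m)\,\rho\quad\text{on }H .
\end{equation}
Suppose $\gamma=c/p^k$ with $k\ge2$, where $c$ is holomorphic and $c_{|H}\ne0$. The term of order $-k$ in $d\gamma\wedge\omega$ must vanish, so
\begin{equation}\label{E:c}
A\,dc+kc\,\rho=0\quad\text{on }H .
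\end{equation}

If $\nu=m$, equation (\ref{E:c}) says that the leading coefficient of $\gamma$ is horizontal for the Bott connection. This coefficient is a non-zero rational section of the $k$-th power of the normal bundle of $H$. So the linear holonomy of $H$ is finite, contrary to hypothesis (3).

If $\nu<m$, equations (\ref{E:A}) and (\ref{E:c}) show that $c^{m-\nu}A^{km}$ is a non-zero constant on $H$. This is impossible, since $A$ vanishes along $Z$.
\end{proof}

\subsection{Formal deformations}

\begin{thm}\label{T:formal}
Let $\omega_\eps\in H^0(X,\Omega^1_X\otimes N)[[\eps]]$ be integrable, with $\omega_0=\omega$. Then there is $G_\eps\in H^0(X,N^{\otimes m})[[\eps]]$ with $G_0=G$ and the following properties.
\begin{enumerate}
\item[(a)] $m\,G_\eps\,d\omega_\eps=dG_\eps\wedge\omega_\eps$.
\item[(b)] For every component $H$ of $\{G=0\}$, of multiplicity $\nu$, we have $G_\eps=u\,p^\nu$ in $A_H[[\eps]]$, where $u$ is a unit and $p\equiv p_0 \bmod\eps$.
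\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $G_\eps$, and $u,p$ for every $H$, are polynomials in $\eps$ satisfying (a) and (b) modulo $\eps^k$. For $k=1$ we take $G_\eps=G$. We will add multiples of $\eps^k$ so that (a) and (b) hold modulo $\eps^{k+1}$. All congruences below are modulo $\eps^{k+1}$.

We have
\[
d\omega_\eps-\frac{dG_\eps}{mG_\eps}\wedge\omega_\eps\equiv\eps^kE ,
\]
where $E$ is a rational twisted $2$-form that is regular outside $\{G=0\}$. Expand $\eta_\eps=\omega_\eps/G_\eps^{1/m}=\sum\eps^l\eta_l$. The $\eta_l$ are rational $1$-forms on $Y$, and they transform under the Galois group by the same character as $\eta_0=\eta$. Moreover
\[
d\eta_\eps\equiv\eps^kd\eta_k\qquad\text{and}\qquad d\eta_k=E/G^{1/m}.
\]
Integrability of $\eta_\eps$ gives $\eta\wedge d\eta_k=0$. By Proposition \ref{P:relative}, $d\eta_k=d\gamma\wedge\eta$ for some $\gamma\in\C(Y)$. After averaging over the Galois group we may take $\gamma\in\C(X)$. Thus
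\[
E=d\gamma\wedge\omega .
\]
A pole of $\gamma$ along a non-invariant hypersurface would be a pole of $E$. By hypothesis (2), $\gamma$ is therefore regular outside $\{G=0\}$.

Fix $H$ and define $h\in A_H$ by $up^\nu\equiv G_\eps+\eps^kh$. Then
\[
d\omega_\eps-\frac1m\Big(\frac{du}{u}+\nu\frac{dp}{p}\Big)\wedge\omega_\eps
\equiv\eps^k\,d\Big(\gamma-\frac{h}{mG}\Big)\wedge\omega .
\]
The left side becomes regular after multiplication by $p$. So the coefficient of $\eps^k$ on the right has at most a simple pole along $H$. By Lemma \ref{L:poles},
\[
\gamma-\frac h{mG}=\frac c{p_0}\qquad\text{for some }c\in A_H .
\]
In particular $\gamma G$ is regular along every $H$, so $\gamma G\in H^0(X,N^{\otimes m})$.

Now put $G'_\eps=G_\eps+m\eps^k\gamma G$. Then $dG'_\eps/(mG'_\eps)\equiv dG_\eps/(mG_\eps)+\eps^kd\gamma$, which gives (a). We also have
\[
G'_\eps\equiv up^\nu+m\eps^k\frac{cG}{p_0}\equiv u\Big(p+\eps^k\frac m\nu c\Big)^{\nu},
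\]
which gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{THM:B}}
Equation (\ref{E:IF}) is linear in $G$. So the forms having an integrating factor of order $m$ make up a Zariski closed set $W$. Suppose that some irreducible component of the variety of integrable forms passes through $\omega$ and is not contained in $W$. Then it contains a formal arc centered at $\omega$ whose generic point lies outside $W$. This contradicts Theorem \ref{T:formal}. \qed

\section{Logarithmic foliations on cyclic covers}\label{S:cyclic}

\subsection{The construction}
Let $Y=\operatorname{Proj}R=\PP(1,1,m,\dots,m)$. The map $Y\to\PP^n$ is a cyclic cover of order $m$ branched along $xy=0$. Its Galois group is generated by $\iota:a\mapsto\zeta a$.

Since $\sum_k\zeta^{-jk}=0$, the form $\eta$ in (\ref{E:def}) is a rational form on $Y$. It satisfies $\iota^*\eta=\zeta^j\eta$. The form $\omega$ is polynomial in $a,b,z$, has weight $m(d+2)$, and is invariant under $\iota$. It is then also invariant under $b\mapsto\zeta b$. Hence it is a polynomial form in $x,y,z$, and it defines a section of $\Omega^1_{\PP^n}(d+2)$. It has the integrating factor
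\begin{equation}\label{E:G}
G=x^{m-j}y^{j}P^m .
\end{equation}
The construction is symmetric under the exchange of $(a,j)$ and $(b,m-j)$.

Write $\zeta^{-jk}=\sum_{0\le l<\varphi(m)}c_{kl}\zeta^l$ with $c_{kl}\in\mathbb Z$. Then $c_{00}=1$, $c_{0l}=0$ for $l>0$, and $\sum_kc_{kl}=0$. For homogeneous $g$, the product $t_l(g)=\prod_k(g^{(k)})^{c_{kl}}$ is a rational function on $Y$, and
\begin{equation}\label{E:units}
\eta=\sum_{i,l}\lambda_i\zeta^l\,\frac{dt_l(g_i)}{t_l(g_i)} .
\end{equation}
If the $\lambda_i$ are independent over $\Q(\zeta)$, this is a presentation as in Section \ref{S:leafwise}. We abbreviate $t_i=t_0(g_i)$ and $Y^\circ=\{ab\ne0\}$.

\begin{lemma}\label{L:general}
Let $e\ge m$, and let $Z\subset Y$ be an irreducible subvariety of positive dimension that meets $Y^\circ$. For general $g\in R_e$, the function $t_0(g)$ is non-constant on $Z$.
\end{lemma}
\begin{proof}
The linear system $R_e$ embeds $Y^\circ$, and $\iota$ acts freely on $Y^\circ$. For general $g$, the set $\{g=0\}$ therefore has codimension one in $Z\cap Y^\circ$. The sets $\{g=g^{(k)}=0\}$ with $k\ne0$ have codimension at least two. Near a point of the first set outside the others, $t_0(g)$ is $g$ times a unit.
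\end{proof}

\subsection{The very general element}
Fix an admissible partition, ordered so that $d_2,d_3\ge m$.

\begin{prop}\label{P:general}
For very general $g_i$ and $\lambda_i$, the following assertions hold.
\begin{enumerate}
\item The $P_i$ are irreducible and distinct, and $t_1,t_2,t_3$ are algebraically independent.
\item The form $\omega$ has no divisorial zeros.
\item The foliation $\F$ defined by $\omega$ and the integrating factor (\ref{E:G}) satisfy the hypotheses of Theorem \ref{THM:B}.
\end{enumerate}
\end{prop}
\begin{proof}
By Bertini's theorem the $g_i$ are irreducible, and the $g_i^{(k)}$ are pairwise non-proportional. So the $P_i$ are irreducible and distinct.

The function $t_1$ is non-constant. Apply Lemma \ref{L:general} to a component of a general fiber of $t_1$, and then of $(t_1,t_2)$. Since $n\ge3$, this shows that $t_1,t_2,t_3$ are algebraically independent. By Lemma \ref{L:tangent}, a subvariety tangent to $\F$ through a general point has codimension at least three. Hence $\F$ is not a pull-back from a surface.

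\smallskip
\emph{Invariant hypersurfaces.} The dominant map $(t_1,t_2)$ contracts only finitely many prime divisors of $Y$ to points. By Lemma \ref{L:general}, $t_3$ is non-constant on each of those which meet $Y^\circ$. By Lemma \ref{L:tangent}, the restriction of $\eta$ to any prime divisor outside $\{abP=0\}$ is then non-zero. So no hypersurface outside $\{G=0\}$ is invariant or is contained in the zero set of $\omega$.

\smallskip
\emph{The hypersurfaces $P_i=0$.} The divisor $D_i=\{g_i=0\}$ maps birationally onto $\{P_i=0\}$. The residue of $\eta$ along $D_i$ is $\lambda_i\ne0$, so $\omega$ does not vanish along $\{P_i=0\}$.

Write $\eta=\lambda_i\,dt_i/t_i+\rho$. Up to inversion, the linear holonomy is the monodromy of $\exp\int\rho/\lambda_i$ on $D_i$. Choose $i'\in\{2,3\}$ different from $i$. By Lemma \ref{L:general}, $t_{i'}$ is non-constant on $D_i$, so it has a zero on a smooth projective model of $D_i$. By (\ref{E:units}), the residue of $\rho/\lambda_i$ along this zero is not rational. Hence the linear holonomy is infinite.

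\smallskip
\emph{The hyperplanes $x=0$ and $y=0$.} By symmetry it suffices to treat $x=0$. Expand
\[
g_i=\sum_r g_{i,r}(b,z)\,a^r,\qquad \log(g_i/g_{i,0})=\sum_{r\ge1}\kappa_{i,r}\,a^r .
\]
The sum over $k$ in (\ref{E:def}) keeps only the terms with $r\equiv j \bmod m$. At the points of $\{x=0\}$ we therefore have
\[
\omega=j\,P\,\Big(\sum_i\lambda_i\phi_i\Big)dx,\qquad \phi_i=b^j\kappa_{i,j},
\]
and the $\phi_i$ are rational functions on this hyperplane.

For $i=2,3$, the polynomial $g_{i,0}$ has a factor $A_i$ involving the variables $z$. The most polar term of $\kappa_{i,j}$ along $A_i=0$ is $(-1)^{j-1}(g_{i,1}/g_{i,0})^j/j$. So $\phi_2$ has a pole along $A_2=0$ and $\phi_3$ does not, and conversely along $A_3=0$. Thus the linear system spanned by the $\phi_i$ has a moving part.

For general $\lambda$, the function $\sum\lambda_i\phi_i$ is then non-zero, and it vanishes along a hypersurface of $\{x=0\}$ not contained in $\{yP=0\}$. This completes the proof of (2) and verifies hypothesis (4) of Theorem \ref{THM:B}.
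\end{proof}

\subsection{Synthesis (Proof of Theorem \ref{THM:A})}
Let $\F$ be as in Proposition \ref{P:general}. It has finitely many invariant hypersurfaces, so it has no rational first integral. Let $G'$ be a rational solution of (\ref{E:IF}) of some order $m'$. Then $G'^{\,m}/G^{m'}$ is a first integral, hence a constant. So $\F$ determines the $\Q$-divisor $\frac1m\operatorname{div}(G)$, which is not integral. In particular $\F$ is not defined by a closed rational $1$-form. This proves assertion (2). The same divisor determines $m$, the pair $\{j,m-j\}$ and the degrees $d_i$, which proves (3).

The set $\Log_{m,j}(d_1,\dots,d_s)$ is irreducible. To prove (1), it suffices to show that it contains the generic point of every formal arc $\omega_\eps$ in $\Fol_d(\PP^n)$ centered at $\omega$. Let $G_\eps$ be given by Theorem \ref{T:formal}. Let $\mathbf k$ be an algebraic closure of $\C((\eps))$, and put $\eta_\eps=\omega_\eps/G_\eps^{1/m}$.

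\smallskip
\emph{Step 1. The factors of $G_\eps$.} After replacing $\eps$ by a root of it, we can write $G_\eps=\prod H_l^{\mu_l}$ up to a unit of $\C[[\eps]]$. Here the $H_l$ are distinct, irreducible over $\mathbf k$, have coefficients in $\C[[\eps]]$, and are non-zero modulo $\eps$.

Let $H$ be a component of $\{G=0\}$ of multiplicity $\nu$. The ring $\cO_{\PP^n,H}[[\eps]]$ is the $\eps$-adic completion of an excellent local ring, so $\prod H_l$ is still squarefree in it. The element $p$ of Theorem \ref{T:formal}(b) is prime in this ring. Therefore $H$ appears in the reduction of exactly one $H_l$. It appears there with multiplicity one, and $\mu_l=\nu$.

Suppose $\mu_l=m$. By (a) the hypersurface $H_l=0$ is invariant, so locally $\omega_\eps=A\,dH_l+H_l\rho$ and $G_\eps=uH_l^m$. The closed form $\eta_\eps$ has at most simple poles over $H_l=0$, with constant residues. Their $m$-th power is the restriction of $A^m/u$ to $H_l=0$. This constant reduces modulo $\eps$ to $\lambda_i^m$ for every $P_i$ dividing the reduction of $H_l$.

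The $\lambda_i^m$ are distinct. So the factors of multiplicity $m$ can be numbered $H_1,\dots,H_s$, with $H_i\equiv P_i\bmod\eps$ up to scalars. In particular $\deg H_i=d_i$, and one of the residues over $H_i$ is a series $\lambda_{i,\eps}\equiv\lambda_i\bmod\eps$.

\smallskip
\emph{Step 2. The branch divisor is still a pair of hyperplanes.} If $m\ge3$, the multiplicities $m-j$, $j$ and $m$ are distinct. By Step 1,
\begin{equation}\label{E:Geps}
G_\eps=x_\eps^{m-j}\,y_\eps^{j}\,(H_1\cdots H_s)^m
\end{equation}
for independent linear forms $x_\eps,y_\eps$.

If $m=2$, Step 1 gives $G_\eps=Q_\eps(H_1\cdots H_s)^2$, where $Q_\eps$ is a quadratic form that reduces to $xy$. Suppose that $Q_\eps$ has rank at least three. The double cover of a general plane, branched along $Q_\eps=0$, is then $\PP^1\times\PP^1$, and the covering involution exchanges the two rulings.

The residues over $H_i$ are $\pm\lambda_{i,\eps}\ne0$. So the preimage of $H_i=0$ splits into two curves, of bidegrees $(\alpha_i,\beta_i)$ and $(\beta_i,\alpha_i)$ with $\alpha_i+\beta_i=d_i$. The form $\eta_\eps$ is regular along the ramification curve, because $Q_\eps=0$ is invariant. The residue theorem on a general line of one ruling gives
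\[
\sum_i\lambda_{i,\eps}(\alpha_i-\beta_i)=0 .
\]
Reducing modulo $\eps$ and using the independence of the $\lambda_i$, we get $\alpha_i=\beta_i$ for all $i$. So every $d_i$ is even, contrary to admissibility. Hence $Q_\eps$ has rank two, and (\ref{E:Geps}) also holds for $m=2$, over $\mathbf k$.

\smallskip
\emph{Step 3. Conclusion.} Take $x_\eps,y_\eps$ as the first two coordinates over $\mathbf k$, and write $x_\eps=a^m$, $y_\eps=b^m$. Then
\[
\eta_\eps=\frac{\omega_\eps}{a^{m-j}b^jH_1\cdots H_s}
\]
is a closed rational form of weight zero on $\operatorname{Spec}(R\otimes\mathbf k)$, and $\iota^*\eta_\eps=\zeta^j\eta_\eps$. It is regular at the generic points of $ab=0$, because the two hyperplanes are invariant.

Let $g_{i,\eps}$ be an irreducible factor of $H_i$ in $R\otimes\mathbf k$, and let $\lambda_i'\ne0$ be the residue of $\eta_\eps$ along it. The residue along $g_{i,\eps}^{(k)}$ is $\zeta^{-jk}\lambda_i'$. So these $m$ conjugates are distinct, and $H_i$ is a scalar multiple of their product. Thus $g_{i,\eps}$ has degree $d_i$. The difference
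\[
\eta_\eps-\sum_i\lambda_i'\sum_k\zeta^{-jk}\,\frac{dg_{i,\eps}^{(k)}}{g_{i,\eps}^{(k)}}
\]
is a polynomial $1$-form of weight zero, so it vanishes. Therefore $\omega_\eps$ has the form (\ref{E:def}) over $\mathbf k$. The generic point of the arc lies in $\Log_{m,j}(d_1,\dots,d_s)$, as required. \qed

\smallskip
For $m=2$, a partition of $d+1$ fails to be admissible only if it has at most two parts, or at most one part greater than $1$, or only even parts. There are at most $O(d)+p(\lfloor(d+1)/2\rfloor)$ such partitions. This gives the count stated in the introduction.

\section{Foliations of degree four}\label{S:four}

\subsection{Proof of Theorem \ref{THM:C}}
(1) For $d\ge4$, apply Theorem \ref{THM:A} with $m=2$ and the partition $(1,\dots,1,2,2)$ of $d+1$. For $d\le3$, every foliation satisfies $(*)$. This is \cite[Theorem A]{CLP} when $d=3$, and it follows from the classification in \cite{CLN96} when $d\le2$.

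(2) Let $d\le2n-3$. The restriction of $T_\F$ to a general line has rank $n-1$ and degree $n-1-d>-(n-1)$. So it has a non-zero section, and the tangential foliation on the space of parametrized lines has positive dimension. If its general leaf is not algebraic, $\F$ is defined by a closed rational $1$-form \cite[Theorem 3]{LPT}. Otherwise $\F$ contains a foliation of positive dimension with algebraic leaves \cite[Proposition 4.10]{LPT}.

Now let $d\ge2n-2$. Take $m=2$ and the partition with $n-1$ parts equal to $2$ and $d+3-2n$ parts equal to $1$. It is admissible. Start with the function $t_i$ of a part equal to $1$, and apply Lemma \ref{L:general} successively to the $n-1$ parts equal to $2$. We obtain $n$ algebraically independent functions among the $t_i$. By Lemma \ref{L:tangent}, the very general element of this component is purely transcendental. By Theorem \ref{THM:A}, it is not defined by a closed rational $1$-form.

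(3) Take $n=3$, $m=2$ and the partition $(1,2,2)$. After a linear change of coordinates, general $g_1,g_2,g_3$ become $b+a$, $z+ab$ and $w+ab$. Then (\ref{E:def}) is the form displayed in the statement.

A very general member determines its invariant surfaces
\[
x=0,\quad y=0,\quad y-x=0,\quad z^2-xy=0,\quad w^2-xy=0 .
\]
These determine the projective coordinates up to finitely many choices. The residues then determine $(\lambda_1:\lambda_2:\lambda_3)$. Hence the component has dimension $15+2=17$. \qed

\end{document}
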